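\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{theorem}{Theorem}
\newtheorem*{conj}{Conjecture}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{remark}
\newtheorem{ex}[thm]{Example}
\newtheorem*{rem}{Remark}

\renewcommand{\labelenumi}{\textup{(\roman{enumi})}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newcommand{\ga}{\Gamma}
\newcommand{\F}{\mathbb{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\h}{\mathcal{H}}
\newcommand{\cont}{\subseteq}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\card}{card}

\begin{document}

\title[Normal Subgroups and Quasi-isometric Embeddability]
{Normal Subgroups and Quasi-isometric \\ Embeddability in Hilbert Space}
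\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  We show that if a finitely generated group embeds quasi-isometrically
  in a Hilbert space, then so do all of its quotients, and all of its
  normal subgroups are finitely generated.  De Cornulier, Tessera and
  Valette conjectured that such a group is virtually abelian.  We do not
  prove the conjecture, but we reduce it to groups in which every proper
  quotient of every finite index subgroup is virtually abelian.
\end{abstract}
\maketitle

\section{Introduction}

E. Guentner and J. Kaminker introduced the Hilbert space compression
$R(\ga)$ of a finitely generated group $\ga$, together with an
equivariant version $R_\ga(\ga)$, in order to decide how good a uniform
embedding in Hilbert space must be to force exactness \cite{GK}.  Some
condition is needed, since D. Osajda has constructed uniformly embeddable
groups that are not exact \cite{Os}.  Guentner and Kaminker showed that
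$R(\ga)>1/2$ is enough, and deduced the following.

\begin{theorem}[\cite{GK}]
  A finitely generated group is exact if it has a uniform embedding in a
  Hilbert space whose image is quasi-geodesic.
\end{theorem}

They also showed that the embeddings in this theorem are precisely the
{\it quasi-isometric embeddings}, that is, the maps $f\colon\ga\to\h$ for
which
\begin{equation*}
  C^{-1}d(x,y)-C\leq \|f(x)-f(y)\|\leq C\,d(x,y)+C
\end{equation*}
for some constant $C$ and a word metric $d$.  We call a finitely
generated group {\it Hilbertian\/} if it has such an embedding.  Only the
obvious examples are known.

\begin{conj}[\cite{CTV}]
  Every Hilbertian group is virtually abelian.
\end{conj}

A Hilbertian group is amenable, by results of Bourgain \cite{Bo} and of
Benjamini and Schramm \cite{BS}.  The conjecture holds for nilpotent
groups \cite{Pa}, for amenable groups with Shalom's property
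$H_{\mathrm{FD}}$ \cite{CTV}, and for solvable groups \cite{CT}.  It also
holds for groups on which simple random walk escapes faster than
diffusively \cite{NP}.  Each of these results rules out groups that have
some additional structure.  Here we assume nothing about $\ga$ and ask
what the embedding itself implies about its algebra.

\begin{thmA}
  Let $\ga$ be a Hilbertian group.
  \begin{enumerate}
  \item Every quotient of $\ga$ is Hilbertian.
  \item Every normal subgroup $N$ of $\ga$ is finitely generated, and has
    distortion $O(r^{1+\eps})$ in $\ga$ for every $\eps>0$.
  \item There is a bound on the number of infinite factors in a chain of
    normal subgroups of $\ga$.
  \end{enumerate}
\end{thmA}

For comparison, the lemma of Milnor and Rosset \cite{Ro} gives finite
generation of $N$ when $\ga$ has subexponential growth and $\ga/N$ is
solvable.  In Theorem~A there is no condition on the quotient.  Neither
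(i) nor (ii) has an analog for groups with $R(\ga)=1$; see
Example~\ref{ex:sharp}.

Theorem~A allows us to pass from a counterexample to the conjecture to a
smallest one.

\begin{thmB}
  Suppose that $\ga$ is Hilbertian and not virtually abelian.  Then some
  finite index subgroup of $\ga$ has a quotient $\Lambda$ such that
  \begin{enumerate}
  \item $\Lambda$ is Hilbertian and not virtually abelian, and
  \item every proper quotient of every finite index subgroup of $\Lambda$
    is virtually abelian.
  \end{enumerate}
\end{thmB}

In particular, the conjecture for torsion groups is reduced to the simple
ones and the residually finite hereditarily just infinite ones
(Corollary~\ref{cor:simple}).  The closest precedents are the reductions
of Grigorchuk's gap conjecture to just infinite groups \cite{Gri,BTY}.
There the hypothesis is a bound on growth, which passes to quotients for
free; here that is the main point to be proved.  The groups in Theorem~B
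are not excluded by our method, so the conjecture itself is not settled in
this paper.

Both theorems come from a statement about arbitrary isometric actions on
Hilbert space, proved in Section~\ref{sec:orbits}.  The standard facts
that we use are recalled in an appendix.

\section{Orbits of a normal subgroup}
\label{sec:orbits}

Throughout, $\ga$ is a group with a finite symmetric generating set $S$
and word length $|g|$.  For a normal subgroup $N$ we write
$|gN|=\min_{n\in N}|ng|$, which is the word length in $\ga/N$.  Hilbert
spaces are real.

An {\it action\/} $(\pi,b)$ of $\ga$ on $\h$ is an action by affine
isometries, $g\cdot x=\pi(g)x+b(g)$.  Thus $\pi$ is an orthogonal
representation, and
\begin{equation}
\label{eq:cocycle}
  b(gh)=b(g)+\pi(g)b(h), \qquad \|b(g)-b(h)\|=\|b(h^{-1}g)\|.
\end{equation}
The cocycle $b$ is {\it sublinear\/} if $\max_{|g|\leq k}\|b(g)\|=o(k)$.
If $E\cont\h$ is a closed $\pi(\ga)$-invariant subspace, then the
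orthogonal projection $b_E$ of $b$ to $E$ defines an action on $E$.

\begin{defn}
  For a normal subgroup $N$ of $\ga$, let
  \begin{equation*}
    \h_N=\{\, v\in\h : \pi(n)v=v \text{ and } \ip{b(n)}{v}=0
         \text{ for all } n\in N \,\},
  \end{equation*}
  and let $P_N$ be the orthogonal projection onto $\h_N$.
\end{defn}

A vector $v$ lies in $\h_N$ exactly when the function
$x\mapsto\ip{x}{v}$ is constant on the orbits of $N$.  Since $\ga$
permutes these orbits, $\h_N$ is $\pi(\ga)$-invariant.  The action of
$\ga$ on $\h_N$ factors through $\ga/N$.  In particular,
\begin{equation}
\label{eq:factor}
  P_Nb(ng)=P_Nb(g) \quad\text{and}\quad P_Nb(n)=0,
  \qquad n\in N,\ g\in\ga .
\end{equation}
So the distance between the orbits $N\cdot 0$ and $Ng\cdot 0$ is at least
$\|P_Nb(g)\|$.  We will show that this bound is attained up to a sublinear
error, even though the orbits need not be close to convex sets.

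\begin{thm}
\label{thm:split}
  Let $(\pi,b)$ be an action of $\ga$, let $N$ be a normal subgroup, and
  put $b'=(1-P_N)b$.  Then
  \begin{equation}
  \label{eq:omega}
    \omega(k):=\max_{|g|\leq k}\ \inf_{n\in N}\|b'(ng)\| = o(k).
  \end{equation}
\end{thm}

For the proof, consider for an arbitrary action the function
\begin{equation*}
  \phi(g)=\inf_{n\in N}\|b(ng)\|.
\end{equation*}
It depends only on the coset $gN$.  By (\ref{eq:cocycle}) and the
normality of $N$ we have $\phi(g^{-1})=\phi(g)$ and
$\phi(gh)\leq\phi(g)+\phi(h)$.  The numbers
$a_k=\max_{|g|\leq k}\phi(g)$ therefore form a subadditive sequence, and
we set
\begin{equation*}
  \lambda=\lim_{k\to\infty}\frac{a_k}{k}=\inf_{k\geq 1}\frac{a_k}{k}.
\end{equation*}

If $\lambda>0$ there are long, almost straight segments that realize the
distance between two orbits.  As in the splitting theorem of Cheeger and
Gromoll \cite{CG}, their translates under $N$ must be almost parallel.
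This produces almost invariant vectors, and we must prevent them from
tending weakly to zero.  We do so by basing the segments at a well chosen
point, in the spirit of Karlsson and Margulis \cite{KM}.

\begin{lem}
\label{lem:line}
  Suppose that $\lambda>0$.  Then for infinitely many $k$ there are
  elements $y_k\in\ga$ with $|y_kN|\leq 2k$ and
  $\|b(y_k)\|\geq\lambda k/2$, such that the unit vectors
  $b(y_k)/\|b(y_k)\|$ converge weakly to a nonzero vector of $\h_N$.
\end{lem}
\begin{proof}
Let $\eps_k=\max_{k\leq j\leq 2k}(a_j-\lambda j)$, so that
$\eps_k=o(k)$.  For each large $k$ choose $g=s_1\cdots s_{3k}$, with
$s_i\in S\cup\{e\}$, such that $\phi(g)=a_{3k}\geq 3\lambda k$.  Write
\begin{equation*}
  h_i=s_1\cdots s_i, \qquad g_i=s_{i+1}\cdots s_{3k}.
\end{equation*}
For $k\leq i\leq 2k$ we have $\phi(h_i)\leq\lambda i+\eps_k$ and
$\phi(g_i)\leq\lambda(3k-i)+\eps_k$, while
$\phi(h_i)+\phi(g_i)\geq 3\lambda k$.  Hence
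\begin{equation}
\label{eq:halves}
  |\phi(h_i)-\lambda i|\leq\eps_k, \qquad
  |\phi(g_i)-\lambda(3k-i)|\leq\eps_k .
\end{equation}
In particular $\phi(g_k)-\phi(g_{2k})\geq\lambda k-2\eps_k$.  For large
$k$ we may therefore fix an index $i$, with $k<i\leq 2k$, such that
\begin{equation}
\label{eq:drop}
  \phi(g_{i-1})\geq\phi(g_i)+\lambda/2 .
\end{equation}
Choose $y_k\in Ng_i$ and $z_k\in Nh_i^{-1}$ such that the vectors
$p_k=b(y_k)$ and $q_k=b(z_k)$ satisfy
\begin{equation*}
  \|p_k\|\leq\phi(g_i)+1/k, \qquad \|q_k\|\leq\phi(h_i)+1/k .
\end{equation*}
Then $|y_kN|\leq 2k$.  By (\ref{eq:halves}), both $\|p_k\|$ and $\|q_k\|$
lie between $\lambda k/2$ and $3\lambda k$ for large $k$, and
\begin{equation}
\label{eq:sum}
  \|p_k\|+\|q_k\|\leq 3\lambda k+o(k).
\end{equation}
Put $u_k=p_k/\|p_k\|$.  Pass to a subsequence along which the letter
$s_i$ is a fixed element $s$ and $u_k$ converges weakly to a vector $v$.
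We will use the expansion
\begin{equation}
\label{eq:expand}
  \|p_k-w\|=\|p_k\|-\ip{w}{u_k}+o(1), \qquad\text{for fixed $w\in\h$}.
\end{equation}

First, $v\neq 0$.  Indeed $sy_k\in Ng_{i-1}$, so (\ref{eq:drop}) gives
\begin{equation*}
  \|p_k-b(s^{-1})\|=\|b(sy_k)\|\geq\phi(g_{i-1})
     \geq\|p_k\|+\lambda/2-1/k .
\end{equation*}
By (\ref{eq:expand}) we obtain $\ip{b(s^{-1})}{v}\leq-\lambda/2$.

Next, $v$ is fixed by $\pi(N)$.  Let $n\in N$.  Since
$z_k^{-1}ny_k\in gN$,
\begin{equation*}
  \|\pi(n)p_k+b(n)-q_k\|=\|b(z_k^{-1}ny_k)\|\geq\phi(g)\geq 3\lambda k .
\end{equation*}
Together with (\ref{eq:sum}) this gives
$\|\pi(n)p_k-q_k\|\geq\|p_k\|+\|q_k\|-o(k)$.  Squaring and dividing by
$\|p_k\|\|q_k\|$, we find that
\begin{equation*}
  \bigl\|\,\pi(n)u_k+q_k/\|q_k\|\,\bigr\|\longrightarrow 0 .
\end{equation*}
The same holds for $n=e$.  Hence $\|\pi(n)u_k-u_k\|\to 0$, and
$\pi(n)v=v$.

Finally, for $n\in N$ we have
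\begin{equation*}
  \|p_k-b(n)\|=\|b(n^{-1}y_k)\|\geq\phi(g_i)\geq\|p_k\|-1/k,
\end{equation*}
so that $\ip{b(n)}{v}\leq 0$ by (\ref{eq:expand}).  As $v$ is fixed by
$\pi(N)$, the function $n\mapsto\ip{b(n)}{v}$ is a homomorphism from $N$
to $\R$.  It takes no positive value, so it is zero.  Thus $v\in\h_N$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:split}]
Apply the lemma to the action on $E=\h_N^{\perp}$, whose cocycle is $b'$.
For this action $E_N=E\cap\h_N=0$.  Hence $\lambda=0$, which is
(\ref{eq:omega}).
\end{proof}

\begin{ex}
  Normality cannot be dropped.  Let the infinite dihedral group act on
  $\R$ in the usual way, and let $N$ be generated by the reflection
  $x\mapsto -x$.  No nonzero vector is fixed by $\pi(N)$, but
  $\inf_{n\in N}\|b(ng)\|=\|b(g)\|$ grows linearly.
\end{ex}

We will also need the following consequence for commuting subgroups.

\begin{cor}
\label{cor:commute}
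  Let $N$ be a normal subgroup of $\ga$ and let $M$ be a subgroup that
  centralizes $N$.  Let $(\pi,b)$ be an action of $\ga$ in which neither
  $\pi(N)$ nor $\pi(M)$ fixes a nonzero vector.  Then $b$ is sublinear.
\end{cor}
\begin{proof}
Here $\h_N=0$, so $\phi(y)=o(|y|)$ by the theorem.  Let $m\in M$.  The
function $x\mapsto\|m\cdot x-x\|$ is $2$-Lipschitz on $\h$, and it is
constant on the orbits of $N$ because $m$ commutes with $N$.  Its value at
$b(y)$ is therefore at most $\|b(m)\|+2\phi(y)$.  It follows that
\begin{equation}
\label{eq:almost}
  \|\pi(m)b(y)-b(y)\|\leq 2\|b(m)\|+2\phi(y)=o(|y|).
\end{equation}
Suppose that $b$ is not sublinear, and apply Lemma~\ref{lem:line} with the
trivial subgroup in place of $N$.  We obtain elements $y_k$ with
$|y_k|\leq 2k$ and $\|b(y_k)\|\geq ck$, for some $c>0$, such that
$b(y_k)/\|b(y_k)\|$ has a nonzero weak limit.  By (\ref{eq:almost}) this
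limit is fixed by $\pi(M)$, a contradiction.
\end{proof}

\section{Quotients and normal subgroups}

From now on $\ga$ is Hilbertian.  By Proposition~\ref{prop:average} we may
fix an action $(\pi,b)$ and a constant $D$ such that
\begin{equation}
\label{eq:linear}
  |g|\leq\|b(g)\|\leq D|g|, \qquad g\in\ga .
\end{equation}
The three parts of Theorem~A are Theorems~\ref{thm:quot}, \ref{thm:fg} and
\ref{thm:length}.  For a normal subgroup $N$ we use the notation $b'$ and
$\omega$ of Theorem~\ref{thm:split}.

\begin{thm}
\label{thm:quot}
  Let $N$ be a normal subgroup of $\ga$.  For all $g\in\ga$,
  \begin{equation}
  \label{eq:quot}
    |gN|-\omega(|gN|)\leq\|P_Nb(g)\|\leq D|gN| .
  \end{equation}
  In particular $\ga/N$ is Hilbertian.
\end{thm}
\begin{proof}
By (\ref{eq:factor}) we may assume that $|g|=|gN|$.  The upper bound is
then clear.  For every $n\in N$,
\begin{equation*}
  |gN|\leq|ng|\leq\|b(ng)\|\leq\|P_Nb(g)\|+\|b'(ng)\| ,
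\end{equation*}
and the lower bound follows on taking the infimum over $n$.  Since
$\omega(k)=o(k)$, the cocycle $P_Nb$ of $\ga/N$ is a quasi-isometric
embedding.
\end{proof}

\begin{thm}
\label{thm:fg}
  Every normal subgroup $N$ of $\ga$ is finitely generated.  If
  $|\cdot|_N$ is a word length on $N$, then for every $\eps>0$ there is a
  constant $C$ such that $|n|_N\leq C|n|^{1+\eps}$ for all $n\in N$.
\end{thm}
\begin{proof}
We push a path in $\ga$ into $N$.  Let $r$ be a positive integer and let
$n\in N$ satisfy $|n|\leq r$.  Choose $e=x_0,x_1,\dots,x_r=n$ in $\ga$
with $|x_j^{-1}x_{j+1}|\leq 1$.  Since $|x_j|\leq r$, there are
$n_j\in N$ such that
\begin{equation*}
  \|b'(x_j)-b'(n_j)\|=\|b'(n_j^{-1}x_j)\|\leq\omega(r)+1 .
\end{equation*}
We take $n_0=e$ and $n_r=n$.  The element $n_j$ may be far from $x_j$ in
$\ga$.  However, $b$ and $b'$ agree on $N$ by (\ref{eq:factor}), so that
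\begin{equation}
\label{eq:push}
  |n_i^{-1}n_j|\leq\|b(n_i^{-1}n_j)\|=\|b'(n_j)-b'(n_i)\|
     \leq D|i-j|+2\omega(r)+2 .
\end{equation}

Fix an integer $L>2D$, and divide $[0,r]$ into at most $L$ intervals with
integer endpoints and lengths at most $\lceil r/L\rceil$.  Since
$\omega(r)=o(r)$, we conclude from (\ref{eq:push}) that there is an $r_L$
with the following property.  If $r\geq r_L$, then every element of $N$ of
length at most $r$ is a product of at most $L$ elements of $N$ of length
at most $2Dr/L$.

As $2D/L<1$, induction on length shows that $N$ is generated by its
elements of length less than $r_L$.  Moreover, the function
$\delta(r)=\max\{\,|n|_N : n\in N,\ |n|\leq r\,\}$ satisfies
$\delta(r)\leq L\,\delta(2Dr/L)$ for integers $r\geq r_L$.  Hence
$\delta(r)=O(r^{\gamma})$ with $\gamma=\log L/\log(L/2D)$, and
$\gamma\to 1$ as $L\to\infty$.
\end{proof}

\begin{thm}
\label{thm:length}
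  Let $N_0\cont N_1\cont\cdots\cont N_l$ be normal subgroups of $\ga$.  At
  most $D^2\card S$ of the factors $N_j/N_{j-1}$ are infinite.
\end{thm}
\begin{proof}
The projections $Q_j=P_{N_{j-1}}-P_{N_j}$ are mutually orthogonal and
commute with $\pi(\ga)$.  Each $Q_jb$ is a cocycle of $\ga/N_{j-1}$, so
that
\begin{equation*}
  \|Q_jb(g)\|\leq|gN_{j-1}|\,\max_{s\in S}\|Q_jb(s)\| .
\end{equation*}
For $g\in N_j$ we have $Q_jb(g)=P_{N_{j-1}}b(g)$.  If $N_j/N_{j-1}$ is
infinite we may let $|gN_{j-1}|\to\infty$ with $g\in N_j$, and
(\ref{eq:quot}) then gives $\max_{s}\|Q_jb(s)\|\geq 1$.  The number of
such $j$ is at most
\begin{equation*}
  \sum_{s\in S}\sum_j\|Q_jb(s)\|^2\leq\sum_{s\in S}\|b(s)\|^2
     \leq D^2\card S. \qedhere
\end{equation*}
\end{proof}

\begin{cor}
\label{cor:maxn}
  A Hilbertian group satisfies the ascending chain condition on normal
  subgroups, is Hopfian, and has only countably many normal subgroups.  If
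  it is finitely presented, so are all of its quotients.  Every infinite
  normal subgroup $N$ satisfies $R_N(N)=1$. \qed
\end{cor}

\begin{ex}
\label{ex:sharp}
  The free group $\F_2$ has $R(\F_2)=1$ \cite{GK}.  Since every countable
  group embeds in a group with two generators, $\F_2$ has a quotient that
  is not uniformly embeddable in Hilbert space \cite{Gro}.  The
  lamplighter group $(\Z/2\Z)\wr\Z$ is amenable and has equivariant
  compression $1$ \cite{Te}, and its subgroup of lamps is normal and not
  finitely generated.
\end{ex}

\section{Abelian normal subgroups and direct products}

We next apply Corollary~\ref{cor:commute} to two kinds of normal subgroup.
We use the fact that a finitely generated group with finite commutator
subgroup has center of finite index.  It implies that a finitely generated
group is virtually abelian if its quotient by a finite normal subgroup is.

\begin{prop}
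\label{prop:abelian}
  Let $A$ be an abelian normal subgroup of the Hilbertian group $\ga$.
  Then $A$ is centralized by a finite index subgroup of $\ga$.  If $\ga/A$
  is virtually abelian, so is $\ga$.
\end{prop}
\begin{proof}
Let $E$ be the space of vectors fixed by $\pi(A)$.  By
Corollary~\ref{cor:commute}, with $N=M=A$, the cocycle $b_{E^\perp}$ is
sublinear.  So $b_E$ is proper, by (\ref{eq:linear}).  Its restriction to
$A$ is a homomorphism, and
\begin{equation}
\label{eq:conj}
  b_E(gag^{-1})=\pi(g)b_E(a), \qquad g\in\ga,\ a\in A .
\end{equation}
It follows that each $a\in A$ has finitely many conjugates.  As $A$ is
finitely generated by Theorem~\ref{thm:fg}, its centralizer $\ga_0$ has
finite index.

Let $W$ be the linear span of $b_E(A)$.  It is finite dimensional, and by
(\ref{eq:conj}) it is fixed pointwise by $\pi(\ga_0)$.  Hence $b_W$ is a
homomorphism on $\ga_0$.  It agrees with $b_E$ on $A$, so its kernel meets
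$A$ in a finite group.  If $\ga/A$ is virtually abelian, then $\ga_0$ has
a finite index subgroup $\ga_1$ with $[\ga_1,\ga_1]\cont A$.  This
commutator subgroup also lies in the kernel of $b_W$, so it is finite.
\end{proof}

The idea of the next proof is that a single vector cannot be evenly spread
over $m$ coordinates for many different values of $m$.  The same
observation underlies the example of signed permutation matrices in
Green's work on the width of transitive sets \cite{Gre}.

\begin{prop}
\label{prop:product}
  Suppose that $\ga$ has a normal subgroup $K_1\times\cdots\times K_n$
  whose factors are permuted transitively by conjugation, are infinite,
  and have finite abelianization.  Then $\log n\leq 4D^2\card S$.
\end{prop}
\begin{proof}
Let $\ga_0$ be the finite index subgroup of elements that normalize every
$K_i$.  Let $p_i$ be the projection onto the vectors fixed by $\pi(K_i)$.
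These projections commute with $\pi(\ga_0)$, and hence with one another.
So $\h$ is the orthogonal sum of the $\pi(\ga_0)$-invariant subspaces
\begin{equation*}
  E_I=\prod_{i\in I}(1-p_i)\prod_{j\notin I}p_j\,\h,
  \qquad I\cont\{1,\dots,n\}.
\end{equation*}
Let $Q_i$ be the projection onto $E_{\{i\}}$.  If $i\notin I$, then
$b_{E_I}$ is a homomorphism on $K_i$, and it vanishes there because $K_i$
has finite abelianization.  If $I$ contains distinct indices $i$ and $j$,
then $b_{E_I}$ is sublinear on $\ga_0$, by Corollary~\ref{cor:commute}
applied to $\ga_0$ with $N=K_i$ and $M=K_j$.  Therefore
\begin{equation}
\label{eq:block}
  \|b(g)-Q_ib(g)\|=o(|g|) \quad\text{and}\quad Q_jb(g)=0,
  \qquad g\in K_i,\ j\neq i .
\end{equation}

For $1\leq m\leq n$ define a seminorm on $\h$ by
\begin{equation*}
  \nu_m(x)=\max_{\card J=m}\ \sum_{j\in J}\|Q_jx\| .
\end{equation*}
It is invariant under $\pi(\ga)$, since $\ga$ permutes the $Q_j$.  Hence
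\begin{equation}
\label{eq:nu}
  \nu_m(b(g))\leq|g|\,\max_{s\in S}\nu_m(b(s)), \qquad g\in\ga .
\end{equation}
We test this inequality on a product of $m$ long elements.  Fix
$\gamma_i\in\ga$ with $\gamma_iK_1\gamma_i^{-1}=K_i$.  Let $h\in K_1$ tend
to infinity, and put $\ell=\|b(h)\|$ and $h_i=\gamma_ih\gamma_i^{-1}$.
Then $\|b(h_i^{\pm1})\|=\ell+O(1)$.

Consider the map $\xi\mapsto b(h_1^{\xi_1}\cdots h_m^{\xi_m})$ on the cube
$\{0,1\}^m$.  Because the $h_i$ commute, each edge in direction $i$ has an
image of length $\|b(h_i)\|$, and each diagonal has an image of length
$\|b(h_1^{\pm1}\cdots h_m^{\pm1})\|$ for some choice of signs.  By Enflo's
inequality (Proposition~\ref{prop:enflo}) there is a product
$g=h_1^{\pm1}\cdots h_m^{\pm1}$ with
\begin{equation*}
  |g|\leq\|b(g)\|\leq(1+o(1))\sqrt{m}\,\ell .
\end{equation*}
On the other hand, writing $h_i^{\pm1}$ first in the product and using
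(\ref{eq:block}), we see that $Q_ib(g)=Q_ib(h_i^{\pm1})$, which has norm
$(1+o(1))\ell$.  So $\nu_m(b(g))\geq(1+o(1))\,m\ell$.  Letting
$\ell\to\infty$ in (\ref{eq:nu}) we obtain
\begin{equation*}
  \max_{s\in S}\nu_m(b(s))\geq\sqrt m, \qquad 1\leq m\leq n .
\end{equation*}
Hardy's inequality (\ref{eq:hardy}), applied to the numbers $\|Q_jb(s)\|$
in decreasing order, now gives
\begin{equation*}
  \log n\leq\sum_{m=1}^n\frac1m
   \leq\sum_{s\in S}\sum_{m=1}^n\Bigl(\frac{\nu_m(b(s))}{m}\Bigr)^2
   \leq 4\sum_{s\in S}\|b(s)\|^2\leq 4D^2\card S. \qedhere
\end{equation*}
\end{proof}

\section{The reduction}

The group theory in this section follows Wilson's analysis of just
infinite groups \cite{Wi}.  Proposition~\ref{prop:product} removes the
case that in his setting leads to branch groups.

\begin{proof}[Proof of Theorem B]
By Corollary~\ref{cor:maxn} there is a normal subgroup that is maximal
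among those whose quotient is not virtually abelian.  That quotient is
Hilbertian by Theorem~\ref{thm:quot}.  We may therefore assume that every
proper quotient of $\ga$ is virtually abelian.

Then $\ga$ has no nontrivial finite normal subgroup, and by
Proposition~\ref{prop:abelian} it has no nontrivial abelian normal
subgroup.  A virtually abelian normal subgroup is finitely generated, so
it has a characteristic abelian subgroup of finite index, and hence it is
trivial as well.  Two nontrivial normal subgroups cannot intersect
trivially, since $\ga$ would embed in a product of two virtually abelian
groups.  As a normal subgroup meets its centralizer in an abelian normal
subgroup, we conclude that
\begin{equation}
\label{eq:centralizer}
  \text{every nontrivial normal subgroup of $\ga$ has trivial
        centralizer.}
\end{equation}
By Theorem~\ref{thm:length} there is a nontrivial normal subgroup $N$ such
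that every nontrivial normal subgroup of $\ga$ contained in $N$ has finite
index in $N$.

Call a nontrivial subgroup $B\cont N$ {\it basal\/} if it has finitely
many conjugates $B_1,\dots,B_n$ in $\ga$, and distinct conjugates commute
elementwise.  For instance, $N$ is basal.  The conjugates of a basal
subgroup generate a normal subgroup $K$.  The intersection of one of them
with the product of the others is central in $K$, so
$K=B_1\times\cdots\times B_n$ by (\ref{eq:centralizer}).  Since $K$ is not
virtually abelian, neither is $B$.  Since $[K,K]$ is nontrivial, it has
finite index in $N$, and so $B$ has finite abelianization.  Thus
Proposition~\ref{prop:product} applies and bounds $n$.  Fix a basal
subgroup $B$ with the largest possible number of conjugates.  Let $\ga_0$
be its normalizer and $C$ its centralizer, and set
\begin{equation*}
  \Lambda=\ga_0/C .
\end{equation*}
The subgroup $\ga_0$ has finite index, so it is Hilbertian, and $\Lambda$
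is Hilbertian by Theorem~\ref{thm:quot}.  The center of $B$ is trivial, so
$B$ embeds in $\Lambda$, and $\Lambda$ is not virtually abelian.  This
proves (i).

For (ii), let $\ga_1$ be a finite index subgroup of $\ga_0$ containing
$C$, and let $M$ be a normal subgroup of $\ga_1$ that properly contains
$C$.  We must show that $\ga_1/M$ is virtually abelian.  It suffices to
find a nontrivial normal subgroup of $\ga$ inside $M$.

Let $\Delta\cont\ga_1$ be a normal subgroup of finite index in $\ga$, and
put $B_0=B\cap\Delta$.  This is an infinite normal subgroup of $\ga_0$.
We claim that $M_0=M\cap B_0$ is nontrivial.  If not, then $M$ centralizes
$B_0$, because both are normal in $\ga_1$.  The centralizer of $B_0$ in
$\ga_0$ is normal in $\ga_0$, so it contains $[M,B]$.  Now
$[M,B]\cont B$, and the conjugates of $B_0$ other than $B_0$ lie in
conjugates of $B$ other than $B$.  So $[M,B]$ centralizes the normal
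closure of $B_0$, and is trivial by (\ref{eq:centralizer}).  This means
that $M\cont C$, a contradiction.

The group $M_0$ is normal in $\ga_1$ and contained in $\Delta$.  So it has
finitely many conjugates in $\ga$, each of them a normal subgroup of
$\Delta$.  Among the nontrivial intersections of such conjugates that are
contained in $M_0$, let $B'$ be minimal.  For $\gamma\in\ga$, the group
$B'\cap\gamma B'\gamma^{-1}$ is either trivial or equal to $B'$.  In the
second case $B'=\gamma B'\gamma^{-1}$, because a positive power of
$\gamma$ normalizes $B'$.  Thus distinct conjugates of $B'$ are normal
subgroups of $\Delta$ with trivial intersection.  They commute, and $B'$
is basal.

An element that normalizes $B'$ must normalize $B$, since $B'\cont B$ and
distinct conjugates of $B$ intersect trivially.  By the choice of $B$, the
normalizer of $B'$ has index at most $[\ga:\ga_0]$, so it equals $\ga_0$.
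Every conjugate of $B'$ other than $B'$ therefore lies in a conjugate of
$B$ other than $B$, and hence in $C$.  As $M$ contains $B'$ and $C$, it
contains the normal closure of $B'$ in $\ga$.
\end{proof}

Recall that an infinite group is {\it hereditarily just infinite\/} if
every proper quotient of every finite index subgroup is finite.

\begin{cor}
\label{cor:simple}
  Let $\ga$ and $\Lambda$ be as in Theorem~\textup{B}.
  \begin{enumerate}
  \item Either $\Lambda$ is residually finite, or it has a smallest
    nontrivial normal subgroup, which is finitely generated and has no
    nontrivial finite quotient.
  \item Suppose that no finite index subgroup of $\ga$ maps onto $\Z$, as
    is the case if $\ga$ is a torsion group.  Then $\Lambda$ is
    hereditarily just infinite, and it is either residually finite or has
    a simple subgroup of finite index.
  \end{enumerate}
\end{cor}
\begin{proof}
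Suppose that the intersection $T$ of the finite index subgroups of
$\Lambda$ is nontrivial.  Proper quotients of $\Lambda$ are finitely
generated and virtually abelian, hence residually finite.  So every
nontrivial normal subgroup contains $T$.  The group $T$ is infinite, since
$\Lambda/T$ is virtually abelian and $\Lambda$ is not, and it is finitely
generated by Theorem~\ref{thm:fg}.  A proper subgroup of finite index in
$T$ would contain a characteristic one, which would be a smaller
nontrivial normal subgroup of $\Lambda$.  This proves (i).

Under the hypothesis of (ii), every virtually abelian quotient of a finite
index subgroup of $\Lambda$ is finite, so $\Lambda$ is hereditarily just
infinite.  If $T$ is nontrivial then it has finite index.  Its proper
quotients are then finite, and so trivial by (i).  Thus $T$ is simple.
\end{proof}

\begin{rem}
  The group $\Lambda$ inherits from $\ga$ each of the following
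  properties: being torsion, satisfying a law, having subexponential
  growth and, by Corollary~\ref{cor:maxn}, being finitely presented.  So
  the reduction can be made within any of these classes.  Our arguments
  use the normal subgroups of $\ga$ throughout, and they give no
  information about a simple group.  What is known in that case is that a
  counterexample would be amenable with diffusive random walk \cite{NP}.
  Whether a group of intermediate growth can be diffusive is itself an
  open problem \cite{EZ}.
\end{rem}

\section{Appendix}

The facts below are known, and we indicate the proofs.  The first rests on
an averaging argument due to Gromov; see \cite{CTV}.

\begin{prop}
\label{prop:average}
  A finitely generated group $\ga$ is Hilbertian if and only if it has an
  action $(\pi,b)$ that satisfies \textup{(\ref{eq:linear})} for some $D$.
\end{prop}
\begin{proof}
Such a cocycle is a quasi-isometric embedding by (\ref{eq:cocycle}).
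Conversely, let $f\colon\ga\to\h$ be a quasi-isometric embedding.  After
replacing $f(x)$ by $f(x)\oplus\delta_x\in\h\oplus l^2(\ga)$ and
rescaling, we may assume that
\begin{equation*}
  d(x,y)\leq\|f(x)-f(y)\|\leq D\,d(x,y), \qquad x,y\in\ga .
\end{equation*}
The Cayley graph of a non-amenable group contains a bi-Lipschitz copy of
the infinite binary tree \cite{BS}, and this tree has no bi-Lipschitz
embedding in Hilbert space \cite{Bo}.  So $\ga$ is amenable.  Let $\mu$ be
a right invariant mean, and put
\begin{equation*}
  \psi(g)=\mu\bigl(x\mapsto\|f(xg)-f(x)\|^2\bigr).
\end{equation*}
Then $\psi(g^{-1}h)=\mu(x\mapsto\|f(xh)-f(xg)\|^2)$ is a mean of kernels
that are conditionally of negative type.  Hence $\psi(g)=\|b(g)\|^2$ for
some action $(\pi,b)$ \cite[Section~2.10]{BHV}, and
$|g|^2\leq\psi(g)\leq D^2|g|^2$.
\end{proof}

\begin{prop}[\cite{En}]
\label{prop:enflo}
  Let $F\colon\{0,1\}^m\to\h$.  For $\xi\in\{0,1\}^m$, let $\xi^{(i)}$ be
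  obtained by changing the $i$-th coordinate and $\bar\xi$ by changing all
  of them.  Then
  \begin{equation*}
    \sum_{\xi}\|F(\xi)-F(\bar\xi)\|^2\leq
      \sum_{i=1}^m\sum_{\xi}\|F(\xi)-F(\xi^{(i)})\|^2 .
  \end{equation*}
\end{prop}
\begin{proof}
Expand $F$ in Walsh functions, with coefficients $\widehat F(J)$ for
$J\cont\{1,\dots,m\}$.  Up to a common factor, the left side is the sum of
$\|\widehat F(J)\|^2$ over the sets $J$ of odd cardinality, and the right
side is $\sum_J\card J\,\|\widehat F(J)\|^2$.
\end{proof}

Finally, Hardy's inequality \cite[Theorem~326]{HLP} states that for
non-negative numbers $t_1,\dots,t_n$,
\begin{equation}
\label{eq:hardy}
  \sum_{m=1}^n\Bigl(\frac{t_1+\cdots+t_m}{m}\Bigr)^2
     \leq 4\sum_{j=1}^n t_j^2 .
\end{equation}

\end{document}
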